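\documentclass{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\bA}{\mathbf A}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\bV}{\mathbf V}
\newcommand{\bM}{\mathbf M}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\QCA}{\mathrm{QCA}}
\newcommand{\Mat}{\mathrm{Mat}}
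\newcommand{\End}{\mathrm{End}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cs}{\mathrm{cs}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Quantum Cellular Automata:\\ The Spectrum Is Not Bounded Below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum cellular automata (QCA) on $\ZZ^d$, modulo stabilization and circuits, form an abelian group. Ji and Yang proved that these groups are the negative homotopy groups of a spectrum. For unitary QCA with finite-dimensional sites, the group has been known to be nonzero only for $d=1$ and $d=3$. We prove that it is nonzero for infinitely many $d$. For each $r$, at least $r$ of the dimensions $d<2^r$ carry a QCA that is not stably a circuit; in particular, this happens for some $4\le d\le 7$. The same count holds over every field containing a primitive $2^r$-th root of unity. The proof does not identify the dimensions individually.
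\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quantum Cellular Automata}
Place a matrix algebra at each point of $\ZZ^d$ and take the tensor product. The result is a \emph{spin system}. The sizes of the matrices are finite but need not be bounded. A \emph{quantum cellular automaton} (QCA) is an automorphism of a spin system that enlarges supports by a bounded amount. The obvious examples are \emph{circuits}, which are finite compositions of automorphisms acting independently on the blocks of a uniformly bounded partition. One also allows \emph{stabilization}, that is, tensoring with the identity of another spin system. We write
\[
\QCA_d=\mathcal Q(\ZZ^d)/\mathcal C(\ZZ^d)
\]
for the abelian group of stabilized QCA modulo circuits. It comes in two versions. In the \emph{unitary case}, which is the one used in physics, the algebras are complex and all maps preserve adjoints. In the \emph{algebraic case} one works over a field $k$ with no involution.

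Ji and Yang \cite{JY1} constructed spaces $\mathbf Q(\ZZ^d)$ with
\[
\pi_0\mathbf Q(\ZZ^d)=\QCA_d\quad(d\ge1),\qquad \mathbf Q(\ZZ^{d-1})\simeq\Omega\mathbf Q(\ZZ^d).
\]
Thus the groups $\QCA_d$ are the negative homotopy groups of a spectrum. In the algebraic case this spectrum deloops the $K$-theory of Azumaya algebras. Their theorem leaves open how far down the spectrum extends: it is compatible with $\QCA_d=0$ for all $d\geq4$. We show that the spectrum has infinitely many nonzero negative homotopy groups.

\subsection{Algebraic K-Theory}
The additive model for the QCA spectrum is the Pedersen--Weibel delooping \cite{PW}. Over a field its negative homotopy groups all vanish, so the analogy supplies no classes. Our argument uses finite-dimensionality through traces, and has three steps.

First, a cyclic permutation of the factors of $W^{\otimes n}$ has nonzero trace, and nonvanishing of the trace passes to tensor factors. Such a symmetry therefore has a preferred implementing operator. We turn this into a numerical invariant of certain homology classes of the QCA spectrum.

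Second, we couple a $\ZZ/2$ gauge field to Majorana fermions and twist the Gauss law by an iterated Pontryagin square. This gives a map from a shift of the Eilenberg--MacLane spectrum $H\ZZ/2^r$ to the negative part of the QCA spectrum. The trace invariant shows that the map has order at least $2^{r-1}$.

Third, the higher homology of $H\ZZ/2^r$ has exponent $2$. Apart from the two lowest ones, each homotopy group of the target can therefore contribute only one factor of $2$ to this order. Hence many of the groups are nonzero.

\subsection{Related Work and a Conjecture}
In the unitary case, $\QCA_1=\QQ_{>0}$ \cite{GNVW} and $\QCA_2=0$ \cite{FH}; see \cite{Haah1,KLH1} for treatments of the latter through invertible subalgebras. A candidate for a nontrivial QCA in three dimensions appeared in \cite{HFH}. Unconditional proofs are recent. Yang \cite{Yang} showed that $\QCA_3$ is not finitely generated, and Kwan, Long and Haah \cite{KLH2} showed that the three-fermion QCA is nontrivial.

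In higher dimensions there are many candidates. Clifford QCA are classified modulo Clifford circuits by algebraic $L$-theory \cite{Haah2}, and QCA associated with Stiefel--Whitney numbers are constructed in \cite{CH,FHH,SWYTC}. To our knowledge, no unitary QCA with finite-dimensional sites in dimension $d\geq4$ was known to be nontrivial against arbitrary stabilized circuits. Sites of infinite dimension lead to a different theory \cite{JST}. Obstruction classes for group actions derived from the spectrum are studied in \cite{JY2}.

We borrow several ideas. Our invertible nets are Haah's invertible subalgebras \cite{Haah1}, in an intrinsic form like Ludewig's Azumaya nets \cite{Lud}. The delooping in Section~\ref{sec:nets} is a variant of those in \cite{PW,JY1,Lud}; we include a proof because we need it equivariantly and for a second theory. Permutations of copies are used to obtain invariants in \cite{JST,Yang}, and traces of symmetry operators in \cite{TZQ,GSSC}. The untwisted algebra of Section~\ref{sec:gauge} is the familiar algebra of fermion hopping operators \cite{BK}, and our twist is motivated by the characteristic-class QCA of \cite{FHH}.

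One would like to know exactly which groups $\QCA_d$ are nonzero, and we do not determine this. For each $r\ge2$ our construction gives an explicit class $x_r\in\QCA_{2^r-1}$. In the unitary case we prove $x_2\neq0$ (Remark~\ref{rem:bottom}). The following remains open for $r\geq3$.

\begin{conjecture*}
The class $x_r$ is nonzero for every $r\geq 2$.
\end{conjecture*}

\subsection{Main Results and Outline}

\begin{introthm}\label{thm:A}
Let $r\geq1$. Work in the unitary case, or over a field containing a primitive $2^r$-th root of unity. Then at least $r$ of the groups $\QCA_d$ with $1\le d<2^r$ are nonzero. In fact, at least $r$ of them fail to be uniquely $2$-divisible.
\end{introthm}

\begin{introcor}\label{cor:B}
\begin{enumerate}
\item The QCA spectrum is not bounded below, both in the unitary case and over every algebraically closed field of characteristic different from $2$.
\item For at least one $d\in\{4,5,6,7\}$, there is a unitary QCA on $\ZZ^d$ that is not stably a circuit.
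\end{enumerate}
\end{introcor}

In Section~\ref{sec:nets} we construct a spectrum $E$ with $\pi_{-j}E\cong\QCA_{j+1}$ for $j\geq0$. Theorem~\ref{thm:A} is deduced from the following statement about it.

\begin{introthm}\label{thm:C}
Under the hypotheses of Theorem~\ref{thm:A}, with $r\geq2$, there is a map of spectra
\[
\overline\Theta\colon\Sigma^{2-2^r}H\ZZ/2^r\longrightarrow\tau_{<0}E
\qquad\text{such that}\qquad 2^{r-2}\,\overline\Theta\not\simeq0 .
\]
\end{introthm}

Section~\ref{sec:trace} defines the trace invariant. Section~\ref{sec:cycles} gives a combinatorial model for the source of $\overline\Theta$. Section~\ref{sec:gauge} constructs the map and computes its invariant, and Section~\ref{sec:proofs} completes the proofs.

\medskip
\noindent\textbf{Conventions and Notations.} Except where $r$ is explicitly varied, we fix $r\geq2$ and put
\[
n=2^r,\qquad D=n-2,\qquad\Lambda=\ZZ/n .
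\]
The group $G$ is cyclic of order $n$ with generator $g$, and $\xi\in k$ is a primitive $n$-th root of unity. In the unitary case $k=\CC$, and algebras, subalgebras and homomorphisms are understood to be compatible with $*$. The proofs are the same in both cases. We regard $\ZZ^j$ as a subset of $\ZZ^{j+1}$, and $U^{+\ell}$ is the $\ell$-neighborhood of $U$.

For a symmetric monoidal category $\bS$, the connective spectrum obtained by group completing the $E_\infty$-space $|\bS|$ is $K(\bS)$. We use two standard facts \cite[IV.4]{Wei}.
\begin{itemize}
\item \emph{Cofinality.} Suppose a submonoid of an $E_\infty$-space is a union of components, and every component can be added to another so as to land in it. Then the inclusion induces isomorphisms on $\pi_i$ of the group completions for $i\geq1$. This follows from the group completion theorem \cite{MS}.
\item \emph{Quillen's construction.} Let $\bS$ be a groupoid in which tensoring with any object is faithful. The category $\bS^{-1}\bS$ has pairs $(A,B)$ as objects. A morphism to $(A',B')$ is an isomorphism class of triples $(C,\,A\otimes C\cong A',\,B\otimes C\cong B')$. The functor $A\mapsto(A,1)$ induces $K(\bS)\simeq K(\bS^{-1}\bS)$.
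\end{itemize}

\section{The Spectrum of Invertible Nets}\label{sec:nets}

\subsection{Nets and Factors}

\begin{defn}
A \emph{net} on $X\subseteq\ZZ^j$ is a $k$-algebra $A$ with finite-dimensional subalgebras $A(U)$, for finite $U\subseteq X$, which increase with $U$, exhaust $A$, and satisfy $A(\emptyset)=k$. For arbitrary $U$, let $A(U)$ be the union over the finite subsets of $U\cap X$. An \emph{isomorphism} $f\colon A\to B$ of nets is an algebra isomorphism such that, for some $\ell$ and all $U$,
\[
f(A(U))\subseteq B(U^{+\ell}),\qquad f^{-1}(B(U))\subseteq A(U^{+\ell}).
\]
Tensor products are filtered by $A(U)\otimes B(U)$, and subalgebras $C\subseteq A$ by $C\cap A(U)$.
\end{defn}

Spin systems are nets in the evident way. A net $A$ is \emph{invertible} if $A\otimes B$ is isomorphic to a spin system for some net $B$. Let $\bA(X)$ be the symmetric monoidal groupoid of invertible nets on $X$.

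In any symmetric monoidal category, the \emph{norm} $NA=\bigotimes_{h\in G}A$ is a $G$-object, with $G$ permuting the factors by translation. Let $\bA_G(X)$ be the groupoid of $G$-objects $A$ of $\bA(X)$ for which there is an equivariant isomorphism $A\otimes B\cong NM$, with $B$ a $G$-object and $M$ a spin system.

A \emph{factor} of a spin system $M$ is a subalgebra $C$ such that multiplication $C\otimes C'\to M$ is an isomorphism of nets. Here $C'$ is the commutant of $C$.

\begin{lemma}\label{lem:split}
Let $C$ be a factor of $M$, and let $B$ be a subalgebra with $C\subseteq B\subseteq M$. Then $C\otimes(C'\cap B)\to B$ is an isomorphism of nets.
\end{lemma}

\begin{proof}
The algebra $M$ is central simple, hence so is $C$. By the Jacobson density theorem, every $C$-subbimodule of $C\otimes C'$ has the form $C\otimes W$. Thus $B=C\otimes(C'\cap B)$ as algebras. An element of $B(U)$ can be written as $\sum c_i\otimes c_i'$ with $c_i\in C(U^{+\ell})$ and $c_i'\in C'(U^{+\ell})$, where $\ell$ is independent of $U$. If the $c_i$ are chosen linearly independent, then $c_i'\in B$.
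\end{proof}

In particular, a factor of $M$ contained in $M(X^{+\ell})$ is a factor of $M(X^{+\ell})$. Pushing it forward along a nearest-point map $X^{+\ell}\to X$ shows that it is isomorphic to an object of $\bA(X)$. Likewise, a $G$-invariant factor of $NM$ contained in $NM(X^{+\ell})$ is isomorphic to an object of $\bA_G(X)$.

\subsection{Delooping}
For $j\geq0$ put $X_0=\ZZ^j$, $X_-=\ZZ^j\times\ZZ_{\le0}$ and $X_+=\ZZ^j\times\ZZ_{\geq0}$.

\begin{defn}\label{def:local}
A \emph{local theory} $\bS$ assigns a symmetric monoidal groupoid $\bS(X)$ to each $X\subseteq\ZZ^j$, functorially in inclusions. It comes with a cofinal class of \emph{standard} objects in each $\bS(X)$, closed under isomorphisms, tensor products and inclusions. We require the following for all $j$.
\begin{enumerate}
\item[(a)] $K(\bS(X_\pm))\simeq0$.
\item[(b)] Let $M\in\bS(\ZZ^{j+1})$ be standard. Consider the simplicial space whose $m$-simplices are the decompositions
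\[
A_0\otimes\cdots\otimes A_{m+1}\xrightarrow{\ \cong\ }M
\]
with $A_0\in\bS(X_-)$, $A_{m+1}\in\bS(X_+)$ and all other $A_i\in\bS(X_0)$. Its face maps tensor adjacent terms. This simplicial space is equivalent to the nerve of a directed poset.
\end{enumerate}
\end{defn}

By (a), the square of inclusions of $X_0$, $X_\pm$ and $\ZZ^{j+1}$ gives a natural map $\Sigma K(\bS(\ZZ^j))\to K(\bS(\ZZ^{j+1}))$. Define
\[
\KK(\bS)=\colim_j\Sigma^{-j}K(\bS(\ZZ^j)).
\]

\begin{prop}\label{prop:deloop}
For a local theory, the maps $\Sigma K(\bS(\ZZ^j))\to K(\bS(\ZZ^{j+1}))$ are isomorphisms on $\pi_i$ for $i\geq1$. Consequently $\tau_{\geq0}\KK(\bS)\simeq K(\bS(*))$, and for $j\geq0$,
\[
\pi_{-j}\KK(\bS)\cong K_0(\bS(\ZZ^j))\cong K_1(\bS(\ZZ^{j+1})).
\]
\end{prop}

\begin{proof}
Let $\mathcal B$ be the realization of the bar construction
\[
[m]\longmapsto|\bS(X_-)|\times|\bS(X_0)|^m\times|\bS(X_+)|.
\]
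It is the pushout of $|\bS(X_-)|\leftarrow|\bS(X_0)|\to|\bS(X_+)|$ in $E_\infty$-spaces. Group completion preserves pushouts, so by (a) the group completion of $\mathcal B$ is $\Sigma K(\bS(\ZZ^j))$.

The homotopy fiber of $\mathcal B\to|\bS(\ZZ^{j+1})|$ over a standard object is the realization of the simplicial space in (b), and so is contractible. The map is therefore an equivalence over the standard components. These are cofinal in the target. Their preimage is cofinal in $\mathcal B$, since any pair $(A_-,A_+)$ can be completed to a pair of standard objects. Now apply cofinality on both sides.
\end{proof}

\begin{prop}\label{prop:Alocal}
Both $\bA$ and $\bA_G$ are local theories. The standard objects are those isomorphic to spin systems and to norms of spin systems, respectively.
\end{prop}

\begin{proof}
Let $\sigma$ be the unit translation into the half-space $X_\pm$. The formula $SA=\bigotimes_{m\geq0}\sigma^mA$ defines a symmetric monoidal endofunctor, since only finitely many terms contribute over each finite set. We have $SA\cong A\otimes\sigma SA\cong A\otimes SA$, naturally and monoidally. Hence the identity acts as zero on all $K$-groups, which proves (a).

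For (b), call a factor $C$ of $M$ a \emph{cut} if $C\subseteq M(X_-^{+\ell})$ and $C'\subseteq M(X_+^{+\ell})$ for some $\ell$. In the equivariant case, also require $C$ to be invariant. A decomposition of $M$ has no automorphisms and is determined up to isomorphism by the images of the $A_i$. It gives a chain of cuts $C_i=A_0\cdots A_i$, for $0\le i\le m$.

Conversely, by Lemma~\ref{lem:split}, a chain of cuts gives a decomposition with terms $C_0$, $C_{i-1}'\cap C_i$ and $C_m'$. These terms are isomorphic to objects on the required subsets, by the remark after that lemma. So the simplicial space is the nerve of the poset of cuts. The poset is directed, because each $M(X_-^{+\ell})$ is a cut.
\end{proof}

Put $E=\KK(\bA)$. Spin systems are cofinal in $\bA$. Ji and Yang \cite[\S\S3, 5]{JY1} prove, in both the algebraic and unitary cases, that $K_1$ of the groupoid of spin systems on $\ZZ^d$ is $\QCA_d$ for $d\geq1$. Therefore
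\begin{equation}\label{eq:groups}
\pi_{-j}E\cong\QCA_{j+1}\qquad(j\geq0).
\end{equation}

\subsection{Norms and the Transfer}\label{ss:transfer}
A \emph{$G$-pair} is a symmetric monoidal category $\bS$ with a full symmetric monoidal subcategory $\bS_G$ of its $G$-objects that contains all norms. A map of $G$-pairs is a symmetric monoidal functor respecting these subcategories.

Since $G$ is abelian, it acts on the functor $N\colon\bS\to\bS_G$ by permuting factors. It also acts on the forgetful functor $\bS_G\to\bS$. The first action, and the loop defined by $g$ in the second, give maps
\[
K(\bS)\wedge BG_+\xrightarrow{\ a\ }K(\bS_G)\xrightarrow{\ \rho\ }\Sigma^{-1}K(\bS).
\]
The composite of the two functors is the tensor power indexed by the finite $G\times G$-set $G$. After group completion, tensor powers give the action of the sphere spectrum. Hence
\[
\rho a\simeq1\wedge t,\qquad t\colon\Sigma^\infty_+BG\longrightarrow S^{-1},
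\]
naturally in the $G$-pair, where $t$ is the transfer determined by this finite set and by $g$.

Let $P$ be the fiber of $t$, and let $\Phi(\bS)$ be the fiber of $\rho$. We obtain a natural map
\begin{equation}\label{eq:assembly}
K(\bS)\wedge P\longrightarrow\Phi(\bS)
\end{equation}
lying over $a$.

Now suppose that $\bS$ and $\bS_G$ are local theories, forming a $G$-pair over each $X$. Taking colimits gives the same structure with $\KK$ in place of $K$. By Proposition~\ref{prop:deloop} and the five lemma, the fiber of $\KK(\bS_G)\to\Sigma^{-1}\KK(\bS)$ has the same $\pi_0$ as $\Phi(\bS(*))$. Thus there is a natural commutative square
\begin{equation}\label{eq:square}
\begin{array}{ccc}
\pi_0(\KK(\bS)\wedge P)&\longrightarrow&\pi_0\Phi(\bS(*))\\
\big\downarrow&&\big\downarrow\\
\pi_0(\KK(\bS)\wedge BG_+)&\xrightarrow{\ a\ }&K_0(\bS_G(*)).
\end{array}
\end{equation}

Write $P_0=\tau_{\geq0}P$. We will use Cartan's computation \cite{Car,Koc} of the stable homology of Eilenberg--MacLane spaces: $H_1(H\ZZ;\ZZ)=0$, and for $i>0$ the group $H_i(H\ZZ;\ZZ)$ is finite with $2$-primary part killed by $2$. By the universal coefficient theorem,
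\begin{equation}\label{eq:cartan}
H_i(H\Lambda;\ZZ)=H_i(H\ZZ;\Lambda)\quad\text{is}\quad
\begin{cases}\Lambda,&i=0,\\0,&i=1,\\ \text{killed by }2,&i\geq2.\end{cases}
\end{equation}

\begin{lemma}\label{lem:P}
The image of $H_D(P_0;\Lambda)\to H_D(BG;\Lambda)\cong\Lambda$ contains $2\Lambda$.
\end{lemma}

\begin{proof}
An $n$-cycle is an odd permutation, so the restriction of $t$ to the bottom cell is the nonzero element of $\pi_0S^{-1}=\ZZ/2$. Hence $\pi_{-1}P=0$, while $\pi_{-2}P=\ZZ$ and the lower groups vanish. This gives a cofiber sequence $P_0\to P\to\Sigma^{-2}H\ZZ$. By \eqref{eq:cartan}, the cokernel of $H_D(P_0;\Lambda)\to H_D(P;\Lambda)$ is killed by $2$. Finally $H_D(P;\Lambda)\cong H_D(BG;\Lambda)$, since $D>0$.
\end{proof}

\section{The Trace Invariant}\label{sec:trace}

Choose a homomorphism $\nu\colon\bar k^\times\to\CC^\times$ that is injective on roots of unity of $2$-power order. This is possible because $\CC^\times$ is divisible. For $k=\CC$ take the identity. For an invertible operator $u$ on a finite-dimensional $\bar k$-vector space, let $\Tr u$ be the sum of the images under $\nu$ of its eigenvalues, with multiplicity. Then
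\[
\Tr(xu)=\nu(x)\Tr u,\qquad\Tr(u\otimes u')=\Tr u\,\Tr u'.
\]
On a representation of a finite $2$-group, $\Tr$ is the Brauer character. Since $\operatorname{char}k\neq2$, it obeys the usual rules for complex characters. In particular,
\begin{equation}\label{eq:dim}
\Tr(g\mid W^{\otimes G})=\dim W.
\end{equation}

We use two $G$-pairs. Let $\bV$ be the groupoid of nonzero finite-dimensional $\bar k$-vector spaces, and let $\bV_G$ consist of the representations with $\Tr g\neq0$. Let $\bM$ be the groupoid of matrix algebras over $\bar k$, and let $\bM_G$ consist of the actions for which $g=\Ad u$ with $\Tr u\neq0$.

Then $\End\colon\bV\to\bM$ is a map of $G$-pairs. So is extension of scalars $\bA(*)\to\bM$, where in the unitary case we forget the involution. Indeed, if $A\otimes B\cong N\End(W)$, then the tensor product of implementers of $g$ on $A$ and $B$ is proportional to the cyclic permutation. By \eqref{eq:dim}, both implementers have nonzero trace.

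\begin{prop}\label{prop:iota}
There is a homomorphism $\iota\colon\pi_0\Phi(\bM)\to\CC^\times$ whose composite with $\pi_0\Phi(\bV)\to\pi_0\Phi(\bM)$ is
\[
\pi_0\Phi(\bV)\longrightarrow K_0(\bV_G)\xrightarrow{\ \Tr g\ }\CC^\times.
\]
\end{prop}

\begin{proof}
Matrix algebras over $\bar k$, invertible bimodules and bimodule isomorphisms form a Picard $2$-groupoid with spectrum $\Sigma^2H\bar k^\times$. Sending an isomorphism of algebras to its bimodule gives $b\colon K(\bM)\to\Sigma^2H\bar k^\times$.

The bimodule of an automorphism $g$ of $A$ is the tensor product of $A$ with the line of implementers of $g$, or with its dual, according to convention. Thus, up to an overall sign, $b\rho\colon K(\bM_G)\to\Sigma H\bar k^\times$ is induced by the symmetric monoidal functor
\[
A\longmapsto\{u\in A^\times:\Ad u=g\}
\]
to $\bar k^\times$-torsors. After extending these torsors along $\nu$, the function $\Tr$ trivializes them, naturally and compatibly with tensor products. So $\nu b\rho$ has a preferred null-homotopy.

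On the fiber $\Phi(\bM)$, the map $\nu b\rho$ has a second null-homotopy, coming from that of $\rho$. Their difference is a map $\Phi(\bM)\to H\CC^\times$. This defines $\iota$, up to a choice of sign.

On $\bV$, the $\End(W)$--$\bar k$ bimodule $W$ gives a null-homotopy of $b\circ\End$. Hence the second null-homotopy, restricted to $\Phi(\bV)$, extends over $K(\bV_G)$. There it trivializes the torsor of implementers by the operator $g|_W$. The two trivializations differ by $\Tr(g\mid W)^{\pm1}$, and we choose the sign to make the exponent $+1$.
\end{proof}

Using \eqref{eq:square} and extension of scalars, we obtain a homomorphism $\pi_0(E\wedge P)\to\CC^\times$, also denoted $\iota$.

\begin{cor}\label{cor:iotabar}
The restriction of $\iota$ to $\pi_0(E\wedge P_0)$ descends to a homomorphism
\[
\bar\iota\colon\pi_0(\tau_{<0}E\wedge P_0)\longrightarrow\CC^\times/\QQ_{>0}.
\]
\end{cor}

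\begin{proof}
Since $P_0$ is connective, there is an exact sequence
\[
\pi_0E\otimes\pi_0P_0\to\pi_0(E\wedge P_0)\to\pi_0(\tau_{<0}E\wedge P_0)\to0 .
\]
The group $\pi_0E$ is generated by central simple algebras $A$, and $A\otimes\bar k\cong\End(W)$ for some $W$. Let $y\in\pi_0P_0$ have image $m\in\pi_0\Sigma_+^\infty BG=\ZZ$. By Proposition~\ref{prop:iota} and \eqref{eq:dim}, we have $\iota([A]\otimes y)=(\dim W)^m\in\QQ_{>0}$.
\end{proof}

\section{The Spectrum of Cycles}\label{sec:cycles}

A \emph{set over $X$} is a set $V$ with a finite-to-one map $\pi\colon V\to X$. Distances in $V$ are measured in $X$. Let $C_i(V)$ be the group of possibly infinite $\Lambda$-linear combinations of tuples $(v_0,\dots,v_i)$ of uniformly bounded diameter, modulo tuples with two equal consecutive entries. With the usual boundary, this is the coarse chain complex, and $Z_i(V)$ denotes its cycles. We regard chain complexes as spectra.

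Maps at bounded distance from each other induce chain homotopic maps, by the prism operator. In particular, $C_*(V)\to C_*(X)$ is a homotopy equivalence when $\pi$ is onto. We also use the standard facts that $C_*(X_\pm)\simeq0$ and that the Mayer--Vietoris map $\Sigma C_*(\ZZ^j)\to C_*(\ZZ^{j+1})$ is an equivalence \cite{BW}. Thus $C_*(\ZZ^j)\simeq\Sigma^jH\Lambda$.

\begin{defn}
The groupoid $\bT(X)$ has objects $(V,z)$, where $V$ is a set over $X$ and $z\in Z_D(V)$. A morphism $(V,z)\to(V',z')$ is a pair $(f,w)$, where $f\colon V\to V'$ is a bijection of bounded displacement, $w\in C_{D+1}(V')$, and
\[
z'=f_*z+\partial w.
\]
Composition is $(f',w')(f,w)=(f'f,\,f'_*w+w')$, and the monoidal product is disjoint union. The groupoid $\bT_G(X)$ is defined in the same way, with $G$ acting freely on $V$ and all data invariant.
\end{defn}

These form a $G$-pair over each $X$. Note that we do not divide the chains $w$ by boundaries.

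\begin{prop}\label{prop:Tlocal}
Both $\bT$ and $\bT_G$ are local theories, with standard objects those isomorphic to some $(V,0)$.
\end{prop}

\begin{proof}
The prism operator shows that $(V,z)\sqcup(V,-z)$ is standard, so standard objects are cofinal. Condition (a) follows from the infinite sum of translates, as in Proposition~\ref{prop:Alocal}.

For (b), a decomposition of $(V,0)$ gives a partition $V=V_0\sqcup\dots\sqcup V_{m+1}$ and a chain $w$. Here $V_0$ lies within bounded distance of $X_-$, $V_{m+1}$ within bounded distance of $X_+$, and the other parts within bounded distance of $X_0$. Call a tuple \emph{mixed} if it is not contained in a single part. By a unique isomorphism of decompositions, we can make $w$ vanish on all unmixed tuples. The only constraint is then that $\partial w$ vanish on mixed tuples. The cycles on the parts are the components of $-\partial w$.

A vertex is therefore a pair $(V_0,w)$. Put $(V_0,w)\le(V_0',w')$ if $V_0\subseteq V_0'$ and $w=w'$ on all tuples that are mixed for both partitions. This is a partial order, since a tuple that is mixed for the first and last of three nested partitions is mixed for the middle one.

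A tuple is mixed for an $m$-simplex exactly when it is mixed for one of its vertices. Moreover, a tuple with a mixed face is mixed. It follows that the $m$-simplices are precisely the chains in this poset. The poset is directed, because $(V_0,w)\le(\pi^{-1}X_-^{+\ell},0)$ for all large $\ell$. The same proof works with invariant data.
\end{proof}

Put $F=\KK(\bT)$. An invariant cycle $z$ on a finite free $G$-set descends to a class $\bar z\in H_D(BG;\Lambda)$. Indeed, the simplicial set of tuples in a nonempty such set is a model for $EG$.

\begin{prop}\label{prop:cl}
There is a map $\cl\colon F\to\Sigma^{-D}H\Lambda$ that identifies the target with $\tau_{<0}F$. Up to sign, the composite
\[
\pi_0(F\wedge BG_+)\xrightarrow{\ a\ }K_0(\bT_G(*))\xrightarrow{(V,z)\mapsto\bar z}H_D(BG;\Lambda)
\]
is induced by $\cl\wedge1$.
\end{prop}

\begin{proof}
For a free $G$-set $V$ over $X$, consider
\begin{equation}\label{eq:zigzag}
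C_*(V)^G\xleftarrow{\ \simeq\ }C_*(V)_{hG}\longrightarrow C_*(V\sqcup X)_{hG}\xleftarrow{\ \simeq\ }C_*(X)_{hG},
\end{equation}
where $G$ acts trivially on $X$ and the first map sums over $G$. These maps are natural in $X$ and in bijections of bounded displacement. They are compatible with disjoint unions in $V$ and addition of chains.

The space $|\bT_G(X)|$ is the homotopy colimit, over the groupoid of sets $V$, of the infinite loop spaces of the two-term complexes $[C_{D+1}(V)^G\to Z_D(V)^G]$. Each of these is a subcomplex of $\Sigma^{-D}C_*(V)^G$. So \eqref{eq:zigzag} gives a natural map
\[
K(\bT_G(X))\longrightarrow\Sigma^{-D}C_*(X)\wedge BG_+ .
\]
Passing to the colimit over $\ZZ^j$ gives $\cl_G\colon\KK(\bT_G)\to\Sigma^{-D}H\Lambda\wedge BG_+$, which on $\pi_0$ is $(V,z)\mapsto\bar z$. The same construction for the trivial group defines $\cl$.

The norm of $V$ is $G\times V$. The map
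\[
\bigoplus_GC_*(V\sqcup X)\longrightarrow C_*((G\times V)\sqcup X)
\]
is $G\times G$-equivariant and restricts to the sum map on $\bigoplus_GC_*(X)$. The stabilizer of a summand is the antidiagonal copy of $G$. Taking homotopy orbits shows that $\cl_G\circ a$ is $\cl\wedge1$ followed by the inversion of $G$. Inversion acts on $H_D(BG;\Lambda)$ by a sign.

It remains to show that $K_0(\bT(\ZZ^j))\to H_D(C_*(\ZZ^j))$ is bijective for $j\geq1$. It is clearly onto. A standard object is a sum of objects on two half-spaces, so its class vanishes. Hence $[V,-z]=-[V,z]$, and every element of $K_0$ is represented by an object. If $\pi_*z$ is a boundary, then $z$ bounds in $V\sqcup\ZZ^j$. In that case $(V,z)\sqcup(\ZZ^j,0)$ is standard, and $[V,z]=0$.
\end{proof}

\section{Twisted Gauge Theories}\label{sec:gauge}

In this section we construct a map $F\to E$ and compute its trace invariant.

\subsection{The Twist}
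For even $i$, the Pontryagin square is a cohomology operation $H^i(-;\ZZ/2^s)\to H^{2i}(-;\ZZ/2^{s+1})$. It sends the reduction of an integral class $x$ to the reduction of $x^2$ \cite{Tho}. Iterating it $r-1$ times gives an operation
\begin{equation}\label{eq:omega}
\omega\colon H^2(-;\FF_2)\to H^n(-;\Lambda),\qquad\omega(x\bmod2)=x^{n/2}\bmod n .
\end{equation}

We use normalized cochains on simplicial sets. The simplicial set $[m]\mapsto Z^2(\Delta^m;\FF_2)$ is a $K(\FF_2,2)$, and we fix a cocycle on it representing $\omega$. The simplicial set $[m]\mapsto C^1(\Delta^m;\FF_2)$ is contractible. So there is a cochain operation $\cs$, natural for all simplicial maps, taking $\zeta\in C^1(L;\FF_2)$ to $\cs(\zeta)\in C^{D+1}(L;\Lambda)$ with
\[
\delta\,\cs(\zeta)=\omega(\delta\zeta).
\]

Given also $\lambda\in C^0(L;\FF_2)$, let $\hat\lambda$ be the $0$-cochain on $\Delta^1\times L$ equal to $0$ at the first end and $\lambda$ at the second. Put $\hat\zeta=\zeta+\delta\hat\lambda$. For a $D$-chain $z$, define
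\[
\beta_z(\zeta,\lambda)=\langle\cs(\hat\zeta),\Delta^1\times z\rangle\in\Lambda .
\]
A cochain pulled back from $L$ vanishes on prisms, since these project to degenerate simplices. Hence a simplex of $z$ contributes only if $\lambda$ is nonzero at one of its vertices. In particular, $\beta_z$ is defined for locally finite $z$ and finitely supported $\lambda$.

\begin{lemma}\label{lem:beta}
For a $D$-cycle $z$ and a $(D+1)$-chain $w$,
\begin{align}
\beta_z(\zeta,\lambda+\lambda')&=\beta_z(\zeta,\lambda)+\beta_z(\zeta+\delta\lambda,\lambda'),\label{eq:cocycle}\\
\beta_{\partial w}(\zeta,\lambda)&=\langle\cs(\zeta+\delta\lambda)-\cs(\zeta),w\rangle.\label{eq:descent}
\end{align}
\end{lemma}

\begin{proof}
The cochain $\delta\,\cs(\hat\zeta)=\omega(\delta\zeta)$ is pulled back from $L$, so it vanishes on $\Delta^1\times w$. Stokes' formula gives \eqref{eq:descent}. For \eqref{eq:cocycle}, apply the same argument to $\Delta^2\times z$, with $\hat\lambda$ equal to $0$, $\lambda$ and $\lambda+\lambda'$ over the three vertices.
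\end{proof}

\subsection{The Gauge-Invariant Net}
A \emph{graph} on a set $V$ over $X$ is a set $\Gamma$ of ordered pairs of distinct elements at uniformly bounded distance. Let $L_\Gamma$ be the simplicial set of tuples $(v_0,\dots,v_i)$ such that, whenever $p<q$, either $v_p=v_q$ or $(v_p,v_q)\in\Gamma$. Then $C^1(L_\Gamma;\FF_2)=\FF_2^\Gamma$. Every chain in $C_*(V)$ is supported on $L_\Gamma$ for some $\Gamma$.

Let $\Cl(V)$ be generated by anticommuting elements $\gamma_v$ with $\gamma_v^2=1$, self-adjoint in the unitary case. Put
\[
\cF_\Gamma=\Cl(V)\otimes\bigotimes_{e\in\Gamma}\Mat_2(k).
\]
This is a net, with each edge located at its first vertex, and it is graded by Clifford parity. We view the second factor as operators on functions of $\zeta\in\FF_2^\Gamma$. The operator $Z_e$ multiplies by $(-1)^{\zeta(e)}$, and $X_e$ flips $\zeta(e)$.

Let $z$ be a $D$-cycle on $L_\Gamma$. Identify a vertex $v$ with its indicator cochain, and define
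\[
(u_v^z\psi)(\zeta)=\xi^{-\beta_z(\zeta,v)}\,\psi(\zeta+\delta v),\qquad\gamma_v^z=\gamma_v\,u_v^z .
\]
These elements of $\cF_\Gamma$ are supported within a bounded distance of $v$. By \eqref{eq:cocycle}, the $u_v^z$ are commuting involutions. So the $\gamma_v^z$ satisfy the same relations as the $\gamma_v$.

Let $s_v$ be the automorphism of $\Cl(V)$ that negates $\gamma_v$ and fixes the other generators. The \emph{gauge transformations} are the commuting involutions
\[
T_v=s_v\otimes\Ad u_v^z,\qquad\text{that is,}\qquad T_v(x)=(-1)^{|x|}\gamma_v^z\,x\,\gamma_v^z .
\]
Let $\cM_\Gamma^z\subseteq\cF_\Gamma$ be the subalgebra fixed by all $T_v$.

\begin{lemma}\label{lem:nets}
\begin{enumerate}
\item The net $\cM_\Gamma^0$ is even and isomorphic to a spin system.
\item For a $(D+1)$-chain $w$ on $L_\Gamma$, conjugation by $\Omega_w=\xi^{\langle\cs(\zeta),w\rangle}$ is an isomorphism of nets $\cM_\Gamma^z\to\cM_\Gamma^{z+\partial w}$.
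\item The net $\cM_\Gamma^z$ is even, and it takes disjoint unions to tensor products. For $\Gamma\subseteq\Gamma'$ there is a canonical isomorphism of nets
\[
\mu\colon\cM_\Gamma^z\otimes\cM^0_{\Gamma'\setminus\Gamma}\longrightarrow\cM_{\Gamma'}^z .
\]
\item The net $\cM_\Gamma^z$ belongs to $\bA(X)$. If $G$ acts freely on $V$ and preserves $\pi$, $\Gamma$ and $z$, then it belongs to $\bA_G(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) When $z=0$, the transformation $T_v$ multiplies a monomial $\gamma^bZ^cX^\phi$ by $(-1)^{(b+\partial c)(v)}$. So the invariants are spanned by the monomials with $b=\partial c$ modulo $2$. These are even, and are generated by the $X_e$ and the elements
\[
S_e=\gamma_v\gamma_{v'}Z_e,\qquad e=(v,v').
\]
Two of the $S_e$ anticommute if their edges share exactly one vertex, and commute otherwise. Choose a total order $<_v$ on the edges at each vertex $v$, and put
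\[
\widetilde Z_e=S_e\prod_{v\in e}\prod_{f<_ve}X_f .
\]
The pair $X_e,\widetilde Z_e$ generates a copy of $\Mat_2(k)$, and distinct copies commute. This change of generators is local in both directions. If $G$ acts freely on $V$, the orders can be chosen equivariantly. Then $G$ permutes the copies freely, so $\cM_\Gamma^0$ is a norm of a spin system.

(2) Formally, $\Omega_w$ is a product of commuting diagonal gates of bounded range. Conjugation by it is therefore an automorphism of the net $\cF_\Gamma$. By \eqref{eq:descent}, it carries $\gamma_v^z$ to $\gamma_v^{z+\partial w}$.

(3) Choose a graph $\widetilde\Gamma$ on $V\sqcup V$ that contains both copies of $\Gamma$ and supports a prism $w$ with $\partial w=z\sqcup(-z)$. Then $\cM_\Gamma^z\subseteq\cM_{\widetilde\Gamma}^{\partial w}$, which is even by (1) and (2). For a disjoint union, $\cF$ is the graded tensor product and each $T_v$ acts on one factor. The fixed algebra is thus the tensor product of the two fixed algebras. By evenness this is the ordinary tensor product, with its ordinary symmetry.

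An element of $\cF_\Gamma(U)$ is fixed by $T_v$ unless $v$ is near $U$. Its components in the joint eigenspaces of the $T_v$ are therefore supported within a bounded distance of $U$. Multiplication by $\gamma_v^z$ changes the eigenvalue of $T_v$ and of no other gauge transformation. Hence $\gamma_v\mapsto\gamma_v^z$ gives an isomorphism of nets
\begin{equation}\label{eq:factor}
\cM_\Gamma^z\otimes\Cl(V)\xrightarrow{\ \cong\ }\cF_\Gamma .
\end{equation}
Tensoring with the matrix algebras on the new edges gives $\cM_\Gamma^z\otimes\cF_{\Gamma'\setminus\Gamma}\cong\cF_{\Gamma'}$. The function $\beta_z$ involves only edges of $\Gamma$. So this isomorphism takes $\gamma_v^0\in\cF_{\Gamma'\setminus\Gamma}$ to $\gamma_v^z\in\cF_{\Gamma'}$. It therefore identifies the fixed algebras, and this defines $\mu$.

(4) With $\widetilde\Gamma$ and $w$ as above, parts (2) and (3) give
\[
\cM_\Gamma^z\otimes\cM_\Gamma^{-z}\otimes\cM^0_{\widetilde\Gamma\setminus(\Gamma\sqcup\Gamma)}\cong\cM_{\widetilde\Gamma}^{\partial w}\cong\cM_{\widetilde\Gamma}^0 .
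\]
Now apply (1). In the equivariant case, $\widetilde\Gamma$ and $w$ can be taken invariant, and all these isomorphisms are equivariant.
\end{proof}

\subsection{The Map of Spectra}
Let $\bT'(X)$ be the category of triples $(V,\Gamma,z)$ with $z$ supported on $L_\Gamma$. A morphism to $(V',\Gamma',z')$ is a morphism $(f,w)$ of $\bT(X)$ such that $f\Gamma\subseteq\Gamma'$ and $w$ is supported on $L_{\Gamma'}$. Define $\bT'_G(X)$ using free actions and invariant data.

The forgetful functors $\bT'\to\bT$ and $\bT'_G\to\bT_G$ induce equivalences of classifying spaces, by Quillen's Theorem~A. Indeed, each comma category is a preorder, and it is directed because graphs can be enlarged.

The pair $(\bA^{-1}\bA,\bA_G^{-1}\bA_G)$ is a $G$-pair. To see fullness, observe that the complement $C$ in an equivariant morphism inherits a unique $G$-action, and that a tensor factor of an object of $\bA_G$ is again in $\bA_G$. The same applies to $\bV$.

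\begin{prop}\label{prop:Theta}
The assignment
\[
\Theta(V,\Gamma,z)=(\cM_\Gamma^z,\ \cM_\Gamma^0)
\]
is a map of $G$-pairs $\bT'(X)\to\bA(X)^{-1}\bA(X)$, natural in $X$. It induces a map $\Theta\colon F\to E$ compatible with the squares \eqref{eq:square}.
\end{prop}

\begin{proof}
Given a morphism $(f,w)$, use $f$ to identify the vertex sets. Send it to the triple
\[
\bigl(\cM^0_{\Gamma'\setminus\Gamma},\ \Ad\Omega_w\circ\mu,\ \mu\bigr).
\]
Compatibility with composition follows from three identities. First, $\Omega_{w+w'}=\Omega_w\Omega_{w'}$. Second, if $w$ is supported on the smaller graph, then $\Ad\Omega_w\circ\mu=\mu\circ(\Ad\Omega_w\otimes1)$. This holds because $\Ad\Omega_w$ sends $\gamma_v^z$ to $\gamma_v^{z+\partial w}$ and fixes the new edges. Third, $\mu$ is associative for $\Gamma\subseteq\Gamma'\subseteq\Gamma''$. Indeed, on the factor belonging to $\Gamma''\setminus\Gamma'$, both composites substitute $\gamma_v^z\in\cF_{\Gamma'}$ for $\gamma_v$; on the other two factors they visibly agree.

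All these maps respect disjoint unions, so $\Theta$ is symmetric monoidal. It respects the equivariant subcategories by Lemma~\ref{lem:nets}(4). Finally, $\bT'$ and $\bA^{-1}\bA$ have naturally the same $K$-theory as $\bT$ and $\bA$, and likewise equivariantly.
\end{proof}

\subsection{Calculations over a Point}
Now let $V$ be finite. Consider the algebra
\[
\mathcal R_\Gamma=\Cl(V)\otimes\mathrm{Fun}(\FF_2^\Gamma,k),
\]
with pointwise multiplication of functions. The algebra $\cF_\Gamma$ acts on it, with $\Cl(V)$ acting by left multiplication. Let $W_\Gamma^z\subseteq\mathcal R_\Gamma$ be the subspace fixed by all the operators $s_v\otimes u_v^z$. We extend scalars to $\bar k$ when regarding it as an object of $\bV$.

\begin{lemma}\label{lem:lift}
We have $\cM_\Gamma^z=\End(W_\Gamma^z)$. The assignment $(V,\Gamma,z)\mapsto(W_\Gamma^z,W_\Gamma^0)$ is a symmetric monoidal functor $\bT'(*)\to\bV^{-1}\bV$ lifting $\Theta$.
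\end{lemma}

\begin{proof}
Right multiplication by $\gamma_v$ changes only the eigenvalue of $s_v\otimes u_v^z$, so $\dim W_\Gamma^z=2^{|\Gamma|}$. The central simple algebra $\cM_\Gamma^z$ acts on this space and has dimension $4^{|\Gamma|}$ by \eqref{eq:factor}. This proves the first claim.

By \eqref{eq:descent}, $\Omega_wW_\Gamma^z=W_\Gamma^{z+\partial w}$. The space $W_\Gamma^0$ is spanned by the even elements $\gamma^{\partial c}Z^c$. Since $D>0$, every $z$ bounds in the complete graph on $V$, and $W_\Gamma^z$ is contained in the corresponding space for that graph. So every $W_\Gamma^z$ is even.

Multiplication in $\mathcal R_{\Gamma'}$ gives a nonzero map
\[
W_\Gamma^z\otimes W^0_{\Gamma'\setminus\Gamma}\longrightarrow W_{\Gamma'}^z .
\]
For $h\in W_\Gamma^z$ we have $\gamma_v^zh=\gamma_vs_v(h)=h\gamma_v$, where $\gamma^z_v\in\cF_\Gamma$. Thus this map intertwines $\mu$, and so is an isomorphism. Multiplication also gives the isomorphisms for disjoint unions. The required coherences hold because multiplication is associative, $\Omega_w$ is central in $\mathcal R$, and even elements on disjoint vertex sets commute.
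\end{proof}

Let $c\in H^2(BG;\ZZ)$ be the Euler class of the character $g\mapsto e^{2\pi i/n}$. Pairing with $c^{D/2}$ is an isomorphism $H_D(BG;\Lambda)\to\Lambda$.

\begin{prop}\label{prop:trace}
For $(V,\Gamma,z)\in\bT'_G(*)$ we have $\Tr(g\mid W_\Gamma^0)>0$ and
\[
\Tr(g\mid W_\Gamma^z)=\nu(\xi)^{\pm\langle c^{D/2},\,\bar z\rangle}\,\Tr(g\mid W_\Gamma^0).
\]
The sign depends only on $D$ and on orientation conventions.
\end{prop}

\begin{proof}
The gauge group is $\FF_2^V$, and $\lambda$ acts on $\mathcal R_\Gamma$ by $s_\lambda\otimes u_\lambda^z$. Here $u_\lambda^z$ is given by the same formula as $u_v^z$, by \eqref{eq:cocycle}. Averaging over this group gives
\begin{equation}\label{eq:average}
\Tr(g\mid W_\Gamma^z)=2^{-|V|}\sum_\lambda\Tr\bigl(s_\lambda g\mid\Cl(V)\bigr)\sum_{\zeta:\ g\zeta=\zeta+\delta\lambda}\nu(\xi)^{-\beta_z(\zeta,\lambda)} .
\end{equation}
Since $n$ is even, $g$ negates the product of the $\gamma_v$ over an orbit $O$. Writing $\lambda(O)=\sum_{v\in O}\lambda(v)$, we get
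\[
\Tr\bigl(s_\lambda g\mid\Cl(V)\bigr)=\prod_{O}\bigl(1-(-1)^{\lambda(O)}\bigr).
\]
So only the pairs $(\zeta,\lambda)$ with
\begin{equation}\label{eq:pairs}
g\zeta=\zeta+\delta\lambda,\qquad\lambda(O)=1\ \text{ for every orbit }O
\end{equation}
contribute to \eqref{eq:average}, and all of them have the same positive weight.

Such pairs exist. If $\lambda$ satisfies the second condition, then $\sum_{h\in G}h\lambda$ is constant, so $\sum_hh\,\delta\lambda=0$. As $\FF_2^\Gamma$ is a free $\FF_2[G]$-module, $\delta\lambda$ lies in the image of $g-1$. This proves positivity for $z=0$. It remains to show that
\begin{equation}\label{eq:beta}
\beta_z(\zeta,\lambda)=\pm\langle c^{D/2},\bar z\rangle
\end{equation}
for every pair satisfying \eqref{eq:pairs}.

Let $B=L_\Gamma/G$. Let $\widehat L$ be the mapping torus obtained from $\Delta^1\times L_\Gamma$ by identifying $(1,x)$ with $(0,g^{-1}x)$. The projection $p\colon\widehat L\to B$ is a circle bundle, with Euler class the pullback of $\pm c$.

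By the first condition in \eqref{eq:pairs}, $\hat\zeta$ descends to $\widehat L$. Also $\delta\zeta$ is invariant, and so descends to a cocycle $\alpha$ on $B$. Since $\delta\hat\zeta=p^*\alpha$, the pair $(\alpha,\hat\zeta)$ defines a class in the relative group $H^2(p;\FF_2)$. This is the cohomology of the disk bundle relative to its boundary. The integral of $\hat\zeta$ around the fiber over an orbit $O$ is $\lambda(O)=1$. Hence this class is the reduction of the integral Thom class $\theta$.

The operation $\omega$ takes the class of $(\alpha,\hat\zeta)$ to that of $(\omega(\alpha),\cs(\hat\zeta))$. By \eqref{eq:omega}, the result is the reduction of
\[
\theta^{n/2}=\pm c^{D/2}\,\theta .
\]
The chain $\Delta^1\times z$ is a cycle in $\widehat L$. Over each simplex of $B$, it is that simplex times the entire fiber, with the coefficient prescribed by the descended cycle $\bar z$. Thus the relative cycle $(0,\Delta^1\times z)$ is, up to sign, the image of $\bar z$ under the Thom isomorphism. Evaluating $(\omega(\alpha),\cs(\hat\zeta))$ on it gives \eqref{eq:beta}.
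\end{proof}

\begin{cor}\label{cor:value}
For $y\in\pi_0(F\wedge P)$, let $\bar y\in H_D(BG;\Lambda)$ be its image under $\cl$ and $P\to\Sigma^\infty_+BG$. Then
\[
\iota(\Theta y)=\nu(\xi)^{\pm\langle c^{D/2},\,\bar y\rangle}.
\]
\end{cor}

\begin{proof}
By Proposition~\ref{prop:trace}, the functor of Lemma~\ref{lem:lift} is a map of $G$-pairs. The class of $\Theta y$ in $\pi_0\Phi(\bM)$ therefore comes from $\pi_0\Phi(\bV)$. By Proposition~\ref{prop:iota} and \eqref{eq:square}, $\iota(\Theta y)$ is the value on $a(y)\in K_0(\bT_G(*))$ of the homomorphism
\[
(V,z)\longmapsto\Tr(g\mid W_\Gamma^z)/\Tr(g\mid W_\Gamma^0).
\]
Now apply Propositions~\ref{prop:trace} and~\ref{prop:cl}.
\end{proof}

\section{Nonvanishing of the Classification Groups}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Proposition~\ref{prop:cl}, truncating $\Theta$ gives a map
\[
\overline\Theta\colon\Sigma^{-D}H\Lambda\longrightarrow\tau_{<0}E .
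\]
Consider the composite
\[
H_D(P_0;\Lambda)\xrightarrow{\ \overline\Theta\wedge1\ }\pi_0(\tau_{<0}E\wedge P_0)\xrightarrow{\ \bar\iota\ }\CC^\times/\QQ_{>0}.
\]
Since $P_0$ is connective, every element of the source lifts to $\pi_0(F\wedge P_0)$. So Corollary~\ref{cor:value} computes the composite, and by Lemma~\ref{lem:P} its image contains $\nu(\xi)^2$. This element has order $2^{r-1}$ in $\CC^\times/\QQ_{>0}$. Hence $2^{r-2}\,\overline\Theta$ is not null.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The degree of a central simple algebra defines a surjection $\QCA_1=\pi_0E\to\QQ_{>0}$. So $\QCA_1$ is not $2$-divisible. Let $m(r)$ be the number of $d$ with $2\le d<2^r$ for which $\QCA_d$ is not uniquely $2$-divisible. We show by induction that $m(r)\geq r-1$. There is nothing to prove for $r=1$.

Let $r\geq2$. If one of $\QCA_{2^r-1}$ and $\QCA_{2^r-2}$ is not uniquely $2$-divisible, then $m(r)\geq m(r-1)+1$ and we are done. So assume that both are uniquely $2$-divisible. By \eqref{eq:groups}, these are the groups $\pi_{-D}E$ and $\pi_{1-D}E$.

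The source of $\overline\Theta$ has no homotopy below degree $-D$. The Postnikov tower therefore gives a finite filtration of $[\Sigma^{-D}H\Lambda,\tau_{<0}E]$, whose graded pieces are subquotients of
\[
H^{D-j}(H\Lambda;\pi_{-j}E),\qquad1\le j\le D .
\]
By \eqref{eq:cartan} and the universal coefficient theorem, such a group vanishes when $\pi_{-j}E$ is uniquely $2$-divisible, and it is killed by $2$ when $D-j\geq2$. Under our assumption, at most $m(r)$ pieces are nonzero, and each of them is killed by $2$. Hence $2^{m(r)}\,\overline\Theta\simeq0$. Theorem~\ref{thm:C} now gives $m(r)\geq r-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
In the cases listed in (1), Theorem~\ref{thm:A} applies for every $r$. For (2), take $r=3$. At least three of $\QCA_1,\dots,\QCA_7$ are nonzero, and $\QCA_2=0$ in the unitary case \cite{FH,Haah1}. So one of $\QCA_4,\dots,\QCA_7$ is nonzero.
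\end{proof}

\begin{remark}\label{rem:bottom}
The class $x_r\in\pi_{-D}E=\QCA_{2^r-1}$ mentioned in the introduction is the image of $1\in\Lambda$ under $\overline\Theta$. It is represented by the net $\cM_\Gamma^z$, where $z$ is the fundamental cycle of $\ZZ^D$.

For $r=2$ in the unitary case, we have $\pi_{-1}E=0$. Then $\overline\Theta$ is determined by $x_2$, and Theorem~\ref{thm:C} shows that $x_2\neq0$. For $r\geq3$, our argument allows the order of $\overline\Theta$ to be accounted for by QCA in lower dimensions. This is why Theorem~\ref{thm:A} counts dimensions without naming them.
\end{remark}

\end{document}
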